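# Logarithmic correction for the susceptibility of the 4-dimensional weakly self-avoiding walk: an induction on the memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof of the theorem of Bauerschmidt, Brydges and Slade that the susceptibility of the continuous-time weakly self-avoiding walk on $\mathbb Z^4$ diverges like $A_g\varepsilon^{-1}(\log\varepsilon^{-1})^{1/4}$. It includes their formulas for the amplitude and the critical point. The proof works with walks throughout, by induction on the range in time of the interaction. It also gives the asymptotics of the partition function and of the endpoint for walks of fixed length.

## 1 Introduction and main result

In dimension four, self-avoidance changes the large-scale behaviour of a random walk by powers of a logarithm. For the susceptibility of the weakly self-avoiding walk, Bauerschmidt, Brydges and Slade [1] proved this by a renormalisation group analysis of a supersymmetric field theory. We prove their theorem by an elementary argument about paths.

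### 1.1 Continuous-time weakly self-avoiding walk

Let $X$ be the walk on $\mathbb Z^4$ which starts at $0$ and jumps to each of its eight neighbours at rate $1$. Write $\mathbb P,\mathbb E$ for its law and expectation, and $p_t(x)=\mathbb P(X(t)=x)$. For $g>0$, set
$$I(T)=\int_0^T\!\!\int_0^T\mathbf 1_{X(s)=X(t)}\,ds\,dt,\qquad c_T=\mathbb E\,e^{-gI(T)},\qquad \chi(g,\nu)=\int_0^\infty c_Te^{-\nu T}dT .$$
The function $\chi$ is the *susceptibility*, and $\nu_c=\inf\{\nu:\chi(g,\nu)<\infty\}$ is the *critical value*. The symbol $\sim$ means that a ratio tends to $1$.

### 1.2 Main result

Let $\mathsf b=1/(2\pi^2)$. The first two theorems are Theorems 1.1 and 1.2 of [1].

**Theorem 1.1.** *For small $g>0$ there is a constant $A_g=(\mathsf bg)^{1/4}(1+O(g))$ such that*
$$\chi(g,\nu_c+\varepsilon)\sim A_g\,\varepsilon^{-1}(\log\varepsilon^{-1})^{1/4}\qquad(\varepsilon\downarrow0).$$

**Theorem 1.2.** *The critical value satisfies $\nu_c=-2g\int_0^\infty p_t(0)\,dt+O(g^2)$.*

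We deduce Theorem 1.1 from a stronger statement about walks of fixed length.

**Theorem 1.3.** *For small $g>0$, as $T\to\infty$,*
$$c_T\sim A_g\,e^{\nu_cT}(\log T)^{1/4}.$$
*There is also a constant $B_g=(\mathsf bg)^{1/4}(1+O(g))$ such that, under $c_T^{-1}e^{-gI(T)}\mathbb P$, the vector $(2B_gT)^{-1/2}(\log T)^{-1/8}X(T)$ converges in law, and with all moments, to a standard Gaussian vector.*

### 1.3 Discussion

The proof in [1] rests on a supersymmetric integral representation, a finite-range decomposition of the Green function, a renormalisation group map constructed in five further papers [2], and a stability theorem for non-hyperbolic dynamical systems [3]. We know of no other proof. The lace expansion [9] and the recent elementary approach [11] require $d>4$. The method of [1] reaches further than ours in other directions, notably to spin systems; see [4].

The fixed-length asymptotics in Theorem 1.3 appear as predictions in [1, Section 1.3]. The closest results we know are those of Brydges and Imbrie [8] for a hierarchical lattice, those of [5] for correlation lengths of finite order, and those of Iagolnitzer and Magnen [13] for a related model.

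Our argument can be described as follows. We penalise only those loops whose duration is at most a *memory* $\tau$. On times much longer than $\tau$, three numbers describe the walk:

- its diffusion constant $D$;
- the weight $a$ gained from its two free ends;
- the probability $U$ that two strands which meet at a point survive the penalty for their other encounters nearby.

Loops of duration $\tau$ are penalised at rate $2gUp_{D\tau}(0)\approx\lambda\tau^{-2}$, where $\lambda=\frac14\mathsf bgU/D^2$. Counting the possible positions of a loop gives
$$\frac{d\log a}{d\log\tau}\approx\frac{d\log D}{d\log\tau}\approx\lambda,\qquad \frac{d\log U}{d\log\tau}\approx-2\lambda .$$
Hence $a\approx D\approx U^{-1/2}\approx(1+\mathsf bg\log\tau)^{1/4}$.

Two observations control the errors. First, the inequality $1-e^{-x}\le x$ bounds the effect of one scale by $\kappa=g/D^2$. This is much larger than $\lambda$, but it suffices as a *relative* error, because $\kappa\lambda$ sums over the scales to $O(g)$. No second-order calculation is therefore needed. Second, the dependence between the two ends of a walk can be measured by exchanging the tails of two copies. This measure of dependence is submultiplicative in the length, so it falls to a high power of $\kappa$ after a bounded number of memory lengths.

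Several ingredients have a history. Finite memory was used by Kesten [14], and induction on the memory by Brydges and Spencer [9]. Bolthausen [7] differentiated with respect to a cutoff on loop durations to construct the three-dimensional polymer measure. The use of polymer partition functions as renormalised parameters is the nonrigorous direct renormalisation of des Cloizeaux [10], applied to $d=4$ by Duplantier [12]. The field-theoretic predictions go back at least to [6]. The factor $U$ is an analogue of the non-intersection probabilities studied by Lawler [15]. The exchange of tails is a form of the classical use of the second exterior power to estimate a spectral gap.

No result from these works is used below. We need only Fourier inversion, Parseval's identity, Cauchy's estimate and the Schwarz lemma.

### 1.4 Organisation

Section 2 defines walks with finite memory on small graphs. Section 3 reduces the theorems to estimates at each scale, stated in Theorem 3.1. These are proved by induction. Section 4 shows how to cut and reconnect walks, Section 5 compares consecutive scales, Section 6 computes the weight of a loop, and Section 7 closes the induction.

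## 2 Finite memory approximation

### 2.1 Networks

A *network* $N$ is a finite graph without isolated vertices, whose edges $e$ are oriented intervals of lengths $t_e$. Loops and multiple edges are allowed. We write $|N|=\sum_et_e$. A *link* is an unoriented simple arc $\gamma$ in $N$, of length $|\gamma|$. Links are integrated using Lebesgue measure on their endpoints. Each network comes with a measurable set of *active* links, which includes all links that pass through no vertex.

Each edge carries an independent copy of $X$, run for time $t_e$, with displacement $X_e$. The sum of the increments along a path $\gamma$ is denoted $X(\gamma)$. No constraint is imposed around cycles. By reversibility, the choice of orientations is immaterial. For $k=(k_e)$ with $k_e\in\mathbb C^4$, and for an event $\mathcal A$, let
$$H_\tau=2g\int_{\gamma\text{ active},\,|\gamma|\le\tau}\mathbf 1_{X(\gamma)=0}\,d\gamma,\qquad Z_\tau(N;k;\mathcal A)=\mathbb E\big[e^{-H_\tau+\sum_ek_e\cdot X_e}\mathbf 1_{\mathcal A}\big].$$
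We omit $\mathcal A$ if it is the sure event, and omit $k$ if it is zero. Subdividing an edge $e$, with $k_e$ assigned to both parts, does not change $Z_\tau$.

There are three basic networks.

- The *line* $[t]$ is an interval of length $t$. Thus $c_T=Z_\tau([T])$ for $\tau\ge T$.
- A *ring* is a circle with one vertex, with all links active.
- The *cross* $\times_t$ consists of two copies of $[-t,t]$, with coordinates $\alpha$ and $\beta$, glued at $0$. Links within either copy are active. The link from $\alpha$ in the first copy to $\beta$ in the second is active exactly when $\beta\le\alpha$.

A network is *$r$-regular* if it has at most six edges, all of length at least $r$, and each vertex is of one of three types: an end of a line, the vertex of a ring, or the centre of a cross. Here the type specifies the degree and, for some labelling of the incident half-edges, the active links of length at most $r$ through the vertex. We write $n_1,n_2,n_4$ for the numbers of vertices of the three types.

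### 2.2 Scales and renormalised parameters

Let $L\ge5000$ be an integer, to be fixed in Lemma 5.2. Constants $c,C$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $L$. We take $g$ small depending on $L$. For $j\ge0$, set
$$\tau_j=L^j,\quad u_j=120\tau_j,\quad h_j=(1+\mathsf bg\log\tau_j)^{1/4},\quad\kappa_j=gh_j^{-2},\quad\ell_j=(h_ju_j)^{1/2}.$$
Then $h_j/h_{j-1}=1+O(g)$, $h_j\le\kappa_j^{-1/2}$, and $\kappa_j^2\tau_j$ is increasing.

A network is *admissible* at scale $j$, with *radius* $r$, if it is $r$-regular and $\kappa_j^2\tau_j\le r\le\tau_j$. It is then admissible at each scale $i\le j$, with radius $\min\{r,\tau_i\}$. It is *short* at scale $j$ if all $t_e\le2u_j$.

Define $\nu_j$ by requiring that $Z_{\tau_j}$ of the ring of length $u_j$ be $e^{\nu_ju_j}$, and put $\nu_{-1}=0$. For $x=(x_e)$, let
$$\mu_j^N(x)=e^{-\nu_j|N|}Z_{\tau_j}(N;0;X_e=x_e\text{ for all }e).$$
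We write $\hat\mu(k)=\sum_x\mu(x)e^{k\cdot x}$ and, for real $k$, $\|\mu\|_k=\sum_x|\mu(x)|e^{k\cdot x}$. The total mass and the normalised transform are
$$M_j(N)=\hat\mu_j^N(0),\qquad\phi_j^N=\hat\mu_j^N/M_j(N).$$
For the ring of length $u_j$, $\mu_j^N$ is a probability measure with the symmetries of the lattice. We call it $\pi_j$. The renormalised parameters are
$$a_j=M_j([u_j]),\qquad U_j=\frac{M_j(\times_{u_j})}{a_j^2},\qquad D_j=\frac1{8u_j}\sum_x\|x\|_2^2\,\pi_j(x).$$
Let $\psi(k)=\sum_{\|z\|_1=1}(e^{k\cdot z}-1)$, so that $\hat p_t=e^{t\psi}$. We will approximate $M_j(N)$, $\phi_j^N$ and $\hat\pi_j$, respectively, by
$$w_j(N)=a_j^{n_1/2}U_j^{n_4},\qquad G_j^N(k)=e^{D_j\sum_et_e\psi(k_e)},\qquad G_j(k)=e^{D_ju_j\psi(k)}.$$

Let $|k|$ be the largest modulus of a coordinate of $k$. Let $S_j$ be the set where $|\mathrm{Re}\,k|\le1/\ell_j$ and $|\mathrm{Im}\,k|\le\pi$, and let $d\xi$ be normalised Lebesgue measure on $[-\pi,\pi]^4$.

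We use three elementary facts. For $k=y+\mathrm i\xi$ with $|y|\le1$ and $|\xi|\le\pi$,
$$|\psi(k)|\le C|k|^2,\qquad\mathrm{Re}\,\psi(k)\le C|y|^2-c|\xi|^2,\tag{2.1}$$
with absolute constants. Next, the formula $p_t(0)=\int e^{t\psi(\mathrm i\xi)}d\xi$ gives, for $t\ge\frac12$,
$$p_t(0)=(4\pi t)^{-2}(1+O(t^{-1})),\qquad\partial_tp_t(0)=O(t^{-3}).\tag{2.2}$$
Finally, if an entire function $f$ vanishes to order $q$ at $0$, then
$$|f(k)|\le(\ell_j|k|)^q\sup_{S_j}|f|\qquad(k\in S_j).\tag{2.3}$$
This is trivial if $\ell_j|k|\ge1$. Otherwise it is the Schwarz lemma on the complex line through $k$.

### 2.3 Exchange of tails

Fix a scale and drop its index. Let $\rho_t=e^{-\nu t-H_\tau}\mathbb P$ be the path measure of the line $[t]$. For $t\ge2\tau$, the *head* $\eta$ and *tail* $\zeta$ of a path are its increment processes during the first and last $\tau$ units of time. Since only links of length at most $\tau$ contribute, we have the following property.

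> **Cutting property.** Cut a network into pieces, each an interval within an edge. Then $e^{-\nu|N|-H_\tau}\mathbb P$ is the product of the measures $\rho$ of the pieces, times a weight in $[0,1]$. This weight depends on a piece of length at least $2\tau$ only through its head and tail.

Let $Q_t$ be the image of $\rho_t\otimes\rho_t$ under the map to $(\eta_1,\eta_2,\zeta_1,\zeta_2,x)$, where $x$ is the *sum* of the two displacements. Let $Q'_t$ be the same measure with $\zeta_1$ and $\zeta_2$ interchanged. Define
$$\Delta_t=Q_t-Q_t',\qquad\|\Delta_t\|_k=\int e^{k\cdot x}\,d|\Delta_t|\quad(k\in\mathbb R^4).$$
Let $\delta$ be the $x$-marginal of $|\Delta_u|$. We write $\Delta_{j,t}$ when the scale matters.

We use two operations on networks. A *shortening* reduces by $u$ the length of an edge with $t_e\ge2u$. An *exchange* takes two oriented segments of length $u$, in different edges, cuts them at their midpoints and reconnects them crosswise. Neither affects the $\tau$-neighbourhoods of the vertices, so the active links of length at most $\tau$ carry over. Longer links play no role at this scale or below.

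**Lemma 2.1.**

*(i) For $s,t\ge2\tau$, $\|\Delta_{s+t}\|_k\le\|\Delta_s\|_k\|\Delta_t\|_k$.*

*(ii) If $N'$ is obtained by shortening $e$, and $*_e$ denotes convolution in $x_e$, then*
$$|\mu^N-\mu^{N'}*_e\pi|(x)\le(\delta*\mu^{[t_e-2u]})(x_e)\prod_{f\ne e}\mu^{[t_f]}(x_f).$$

*(iii) An exchange changes $M(N)$ by at most $\|\Delta_u\|_0\prod M([t])$. The product is over the intervals that remain of the edges when the two segments are deleted.*

*Proof.* Let $W(\zeta,\eta)\in[0,1]$ be the weight for joining a tail to a head.

(i) Compose two measures on pairs by joining the first tail to the first head and the second tail to the second head, with weights $W$, and adding the displacements. Then
$$Q_s\circ Q_t=Q_s'\circ Q_t'=Q_{s+t},\qquad Q_s\circ Q_t'=Q_s'\circ Q_t=Q'_{s+t}.$$
Hence $\Delta_s\circ\Delta_t=2\Delta_{s+t}$, and the bound follows from $W\le1$.

(ii) Cut two consecutive segments of length $u$ from the start of $e$. By the cutting property, $\mu^N$ is an integral against $Q_u$ and the measures $\rho$ of the other pieces. The weight has the form $W(\zeta_1,\eta_2)\,W'(\eta_1,\zeta_2,\text{other pieces})$ and lies in $[0,1]$.

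If $Q_u$ is replaced by $Q'_u$, the second segment is joined to itself and forms a ring, while the first takes the place of the pair. The integral becomes $\mu^{N'}*_e\pi$. In the difference, bound the weight by $1$.

(iii) Write $M(N)$ in the same way, with $Q_u$ for the two chosen segments. Replacing $Q_u$ by $Q_u'$ performs the exchange. ∎

## 3 Reformulation in renormalised parameters

### 3.1 Estimates at each scale

For $j\ge3$, define
$$v_j(\tau)=2gU_{j-1}\,p_{D_{j-1}\tau}(0),\qquad J_j=\int_{\tau_{j-1}}^{\tau_j}\tau v_j(\tau)\,d\tau.$$

**Theorem 3.1.** *There are $L$ and $K$ such that the following hold for small $g$ and all $j\ge0$.*

**(I1)** *The ratios $a_j/h_j$, $D_j/h_j$ and $U_jh_j^2$ are within $Kg$ of $1$, and $|\nu_j-\nu_{j-1}|u_j\le K\kappa_j$.*

**(I2)** *$|\hat\pi_j-G_j|\le K\kappa_j$ on $S_j$.*

**(I3)** *$e^{k\cdot x}\mu_j^{[u_j]}(x)\le Kh_j\ell_j^{-4}$ for all $x$ and all real $k\in S_j$.*

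**(I4)** *If $N$ is short and admissible at scale $j$, with radius $r$, then for $k\in S_j$,*
$$\Big|\frac{M_j(N)}{w_j(N)}-1\Big|\le K\kappa_j\log\frac{u_j}r,\qquad|\phi_j^N(k)-G_j^N(k)|\le K\kappa_j\ell_j|k|.$$

**(I5)** *$\|\Delta_{j,3\tau_j}\|_k\le K\kappa_j$ for all real $k\in S_j$.*

*Moreover, for $j\ge3$,*
$$\Big(\log\frac{a_j}{a_{j-1}},\ \log\frac{D_j}{D_{j-1}},\ \log\frac{U_j}{U_{j-1}}\Big)=(1,1,-2)J_j+O(\kappa_jJ_j),\tag{3.1}$$
$$\nu_j-\nu_{j-1}=-(1+O(\kappa_j))\int_{\tau_{j-1}}^{\tau_j}v_j(\tau)\,d\tau.\tag{3.2}$$

The scales $j\le2$ are immediate. All networks involved have bounded length, so $H_{\tau_j}=O(g)$ pointwise. Every path measure then has density $1+O(g)$ with respect to $\mathbb P$. For $\mathbb P$ itself, $\Delta_t=0$ by independence of increments. This gives (I1)–(I5), with (2.3) supplying the factor $\ell_j|k|$ in (I4). Expansion of $e^{-H_{\tau_2}}$ to first order also gives
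$$\nu_2=-2g\int_0^{\tau_2}p_t(0)\,dt+O(g^2).\tag{3.3}$$

### 3.2 Solution of the recursion

**Lemma 3.2.** *Let $3\le n\le\infty$. Suppose that (3.1) holds for $3\le j\le n$, and that the three ratios in (I1) lie in $[\frac12,2]$ for $j<n$. Then these ratios are $1+O(g)$ for $j\le n$, uniformly in $n$. If $n=\infty$, then*
$$a_j\sim A_g(\log\tau_j)^{1/4},\qquad D_j\sim B_g(\log\tau_j)^{1/4},$$
*where $A_g$ and $B_g$ are both $(\mathsf bg)^{1/4}(1+O(g))$.*

*Proof.* By (2.2),
$$J_j=\tfrac14\mathsf bg(\log L)\frac{U_{j-1}}{D_{j-1}^2}(1+O(L^{-j})),\qquad J_j\asymp gh_j^{-4}.\tag{3.4}$$
Therefore
$$\sum_j\kappa_jJ_j\le Cg^2\sum_j(1+\mathsf bgj\log L)^{-3/2}=O(g).$$
The leading terms of (3.1) cancel for $D_j/a_j$ and for $U_ja_j^2$. So these two sequences are $1+O(g)$, and they converge if $n=\infty$. The same then holds for $\theta_j=U_ja_j^4/D_j^2$. Since $J_j=O(\kappa_j)$,
$$a_j^4-a_{j-1}^4=4a_{j-1}^4J_j(1+O(\kappa_j))=\mathsf bg(\log L)\,\theta_{j-1}\big(1+O(\kappa_j+L^{-j})\big).$$
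Summation gives $a_j^4=h_j^4(1+O(g))$. If $n=\infty$, it also gives $a_j^4\sim\theta_\infty\mathsf bg\log\tau_j$, because $\kappa_j\to0$. ∎

### 3.3 Proof of Theorems 1.1–1.3 assuming Theorem 3.1

*Proof of Theorem 1.3.* By (I1), $\nu_j$ has a limit $\nu_\infty$, and $|\nu_j-\nu_\infty|\tau_j=O(\kappa_j)$. For $\tau_{j-1}<T\le\tau_j$, the line $[T]$ is short and admissible at scale $j$, with radius $T$. By (I4) and Lemma 3.2,
$$c_T=e^{\nu_jT}M_j([T])=e^{\nu_\infty T}a_j(1+O(\kappa_j))\sim A_ge^{\nu_\infty T}(\log T)^{1/4}.$$
In particular, $\nu_\infty=\nu_c$.

The moment generating function of the endpoint is $\phi_j^{[T]}$. By (I4), its value at $y/\sqrt{2D_jT}$ converges to $e^{y\cdot y/2}$ for $y$ in a fixed neighbourhood of $0$. This implies convergence in law and of all moments. ∎

*Proof of Theorem 1.1.* Let $f(T)=c_Te^{-\nu_cT}$, so that
$$\varepsilon\chi(g,\nu_c+\varepsilon)=\int_0^\infty f(s/\varepsilon)e^{-s}ds.$$
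Divide by $(\log\varepsilon^{-1})^{1/4}$ and apply dominated convergence, using $f(T)\sim A_g(\log T)^{1/4}$ and the local boundedness of $f$. ∎

*Proof of Theorem 1.2.* By (I1), $|U_{j-1}-1|+|D_{j-1}-1|\le Cgj$, while $U_{j-1}\le2$ and $D_{j-1}\ge\frac12$. Thus (3.2) and (2.2) give
$$\nu_j-\nu_{j-1}=-2g\int_{\tau_{j-1}}^{\tau_j}p_t(0)\,dt+O(g^2jL^{-j}).$$
Sum over $j\ge3$ and add (3.3). ∎

### 3.4 Induction hypothesis

From now on we fix $n\ge3$ and **assume (I1)–(I5) at all scales less than $n$, with $K=g^{-1/8}$**. We will prove all assertions of Theorem 3.1 at the scales up to and including $n$, with constants that depend only on $L$. For small $g$ these constants are less than $g^{-1/8}$, so the theorem follows by induction.

## 4 Surgery at a fixed scale

In this section we fix a scale less than $n$ and drop its index. The hypothesis implies that the ratios in (I1) lie in $[\frac12,2]$. For real $k\in S$, it gives $\|\pi\|_k\le C$ and, by Lemma 2.1(i),
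$$\|\Delta_u\|_k\le(\kappa^{7/8})^{40}=\kappa^{35}.\tag{4.1}$$
For short admissible $N$ and real $k\in S$, it gives
$$M(N)\asymp w(N)\ge c\kappa^3,\qquad\|\mu^N\|_k\le Cw(N).\tag{4.2}$$
Here we used $n_4\le3$, and the fact that $K\kappa\log(u/r)\le\kappa^{7/8}\log(120\kappa^{-2})$ is small.

### 4.1 Removal of rings

**Lemma 4.1.** *Let $k\in S$ be real and let $t\le2L^3u$. Then $\|\mu^{[t]}\|_k\le Ch$. If also $t\ge u$, then $e^{k\cdot x}\mu^{[t]}(x)\le C\kappa^{-2}\ell^{-4}$ for all $x$.*

*Proof.* The first bound is trivial for $t\le1$, and is (4.2) for $\tau\le t\le2u$. For $1<t<\tau$, choose $l$ with $\tau_{l-1}<t\le\tau_l$. Then $\mu^{[t]}=e^{(\nu_l-\nu)t}\mu_l^{[t]}$, and $|\nu_l-\nu|t\le1$ by (I1). So (4.2) at scale $l$ gives the bound.

For $t>2u$, Lemma 2.1(ii) gives
$$\|\mu^{[t]}\|_k\le C\|\mu^{[t-u]}\|_k+\|\mu^{[t-2u]}\|_k,$$
which we iterate at most $2L^3$ times.

The second bound follows from $\mu^{[t]}\le\mu^{[u]}*\mu^{[t-u]}$, from (I3), and from $Kh^2\le\kappa^{-2}$. ∎

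For a set $F$ of edges, define
$$\|\mu\|_{k,F}=\sum_{(x_e)_{e\notin F}}\ \sup_{(x_e)_{e\in F}}|\mu(x)|e^{k\cdot x}.$$
This bounds the sum of $|\mu(x)|e^{k\cdot x}$ over any set on which the coordinates in $F$ are determined by the others.

**Lemma 4.2.** *Let $N$ have at most $20$ edges, of lengths at most $2L^3u$. Let $k\in S$ be real, and let $|F|\le2$.*

*(i) An exchange changes $M(N)$ by $O(\kappa^{10})$.*

*(ii) Let $N'$ be obtained by shortening each edge $e$ a total of $m_e\ge0$ times, and suppose that the edges in $F$ retain length at least $2u$. Then*
$$\Big\|\mu^N-\mu^{N'}*\bigotimes_e\pi^{*m_e}\Big\|_{k,F}\le C\kappa^{10}\ell^{-4|F|}.$$

*Proof.* Consider one exchange (with $F=\varnothing$) or one shortening. Lemma 2.1, (4.1) and Lemma 4.1 bound the error by
$$C\kappa^{35}h^{22}(\kappa^{-2}\ell^{-4})^{|F|}.$$
Indeed, at most $22$ intervals remain, and each edge in $F$ leaves an interval of length at least $u$. Now use $h\le\kappa^{-1/2}$. The number of shortenings is bounded, and convolution with $\pi$ multiplies the norm by at most $C$. ∎

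Let $N$ be admissible, with edges of length at most $2L^3u$. Its *reduction* $N^-$ is obtained by shortening each edge longer than $2u$ until its length lies in $(u,2u]$. The reduction is short and admissible, with the same radius and the same $w$. By Lemma 4.2 and (4.2),
$$M(N)=M(N^-)(1+O(\kappa^7)),\qquad\phi^N(k)=\phi^{N^-}(k)\prod_e\hat\pi(k_e)^{m_e}+O(\kappa^7)\quad(k\in S).\tag{4.3}$$
In particular, (4.2) extends to all such $N$.

### 4.2 Pinning and factorisation

The next lemma shows that fixing the displacement of a long edge costs a factor $\ell^{-4}$, whatever the rest of the network is.

**Lemma 4.3.** *For real $y\in S$, $\int|\hat\pi(y+\mathrm i\xi)|^3d\xi\le C\ell^{-4}$. If $N,k,F$ are as in Lemma 4.2, and the edges in $F$ have length at least $5u$, then*
$$\|\mu^N\|_{k,F}\le C\ell^{-4|F|}\big(\|\mu^N\|_k+\kappa^{10}\big).$$

*Proof.* Since $\pi\le\mu^{[u]}$, Parseval's identity and (I3) give
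$$\int|\hat\pi(y+\mathrm i\xi)|^2d\xi\le CKh\ell^{-4}.$$
By (I2), $|\hat\pi|^3\le C|G|+K\kappa|\hat\pi|^2$. The first claim follows, since $\int|G|\,d\xi\le C\ell^{-4}$ by (2.1), and $K^2\kappa h\le1$.

Fourier inversion now gives $e^{y\cdot x}\pi^{*3}(x)\le C\ell^{-4}$. Shorten each edge in $F$ three times, to obtain $N'$. By Lemma 4.2,
$$\|\mu^N\|_{k,F}\le C\ell^{-4|F|}\big(\|\mu^{N'}\|_k+\kappa^{10}\big).$$
By symmetry, $\hat\pi(k_e)\ge1$. So Lemma 4.2 with $F=\varnothing$ gives $\|\mu^{N'}\|_k\le\|\mu^N\|_k+C\kappa^{10}$. ∎

**Lemma 4.4.** *If $N$ is $\tau$-regular and all its edge lengths lie in $[u,2u]$, then $M(N)=w(N)(1+O(\kappa^7))$.*

*Proof.* We begin with lines. Let $f(s)=\log(M([u+s])/a)$, which is bounded on $[0,2u]$ by (4.2)–(4.3). An exchange turns two copies of $[u+s]$ into $[u]$ and $[u+2s]$. Hence $2f(s)=f(2s)+O(\kappa^{10})$ for $s\le u$. A shortening gives $f(s+u)=f(s)+O(\kappa^{10})$. Therefore
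$$2\sup_{[0,u]}|f|\le\sup_{[0,u]}|f|+C\kappa^{10},$$
and so $f=O(\kappa^{10})$.

Now let $N$ have $m=\frac12n_1+n_2+2n_4$ edges. Adjoin $2m$ separate copies of $[u]$, which multiplies $M(N)$ by $a^{2m}$. At each end of each edge in turn, exchange the segment of length $u$ starting there with one of these copies. The result is a disjoint union of the lines $[t_e]$ and of one star, with legs of length $u$, for each vertex.

The three types of star are $[u]$, $[2u]$ and $\times_u$. By Lemma 4.2(i) and the result for lines,
$$M(N)a^{2m}=a^m\,a^{n_1+n_2}(Ua^2)^{n_4}(1+O(\kappa^{10}))+O(\kappa^{10}).$$
Divide by $a^{2m}$ and use $w(N)\ge c\kappa^3$. ∎

## 5 Change of scale

Throughout Sections 5–7, $3\le j\le n$.

### 5.1 First moment bound

**Lemma 5.1.** *Let $N$ be short and admissible at scale $j$. Let $k\in S_j$ and $\tau\in[\tau_{j-1},\tau_j]$. For every link with $|\gamma|\ge\tau_{j-1}$,*
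$$|Z_\tau(N;k;X(\gamma)=0)|\le C\ell_j^{-4}Z_{\tau_{j-1}}(N).\tag{5.1}$$
*Consequently,*
$$Z_\tau(N;k)=Z_{\tau_{j-1}}(N;k)+O(\kappa_j)Z_{\tau_{j-1}}(N).\tag{5.2}$$

*Proof.* The left side of (5.1) can only increase if we replace $k$ by its real part and lower the memory to $\tau_{j-2}$. Subdivide $N$ at the endpoints of $\gamma$. There are now at most eight edges, so $\gamma$ contains an edge of length at least $\tau_{j-1}/8\ge5u_{j-2}$. The condition $X(\gamma)=0$ determines the displacement of this edge from the others.

Lemma 4.3 and (4.2) at scale $j-2$ give the bound $C\ell_j^{-4}e^{\nu_{j-2}|N|}w_{j-2}(N)$. By (I1), and (4.2) at scale $j-1$, this is comparable to the right side of (5.1).

For (5.2), apply $1-e^{-x}\le x$ to $x=H_\tau-H_{\tau_{j-1}}$, and use (5.1) at memory $\tau_{j-1}$. The links have total measure $O(\tau_j^2)$, and $g\tau_j^2\ell_j^{-4}\le\kappa_j$. ∎

By Lemma 4.2, the ring of length $u_j=Lu_{j-1}$ has transform $\hat\pi_{j-1}^L+O(\kappa_j^{10})$ at scale $j-1$. Thus (5.2) gives
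$$(\nu_j-\nu_{j-1})u_j=O(\kappa_j),\qquad\hat\pi_j=\hat\pi_{j-1}^L+O(\kappa_j)\quad\text{on }S_j.\tag{5.3}$$
For general $N$ as in the lemma, it then gives
$$M_j(N)=M_{j-1}(N)(1+O(\kappa_j)),\qquad\phi_j^N=\phi_{j-1}^N+O(\kappa_j)\quad\text{on }S_j.\tag{5.4}$$
Apply (5.4) to $[u_j]$ and $\times_{u_j}$, and shorten their edges to length $u_{j-1}$. Apply Cauchy's estimate to the second derivatives of (5.3) at $0$. The result is
$$\frac{a_j}{a_{j-1}},\ \frac{U_j}{U_{j-1}},\ \frac{D_j}{D_{j-1}}=1+O(\kappa_j).\tag{5.5}$$
By Section 3.1, (5.5) and the first part of (5.3) also hold for $j=1,2$. By (2.1) and the mean value theorem, (5.5) implies that for $t\le2u_j$,
$$e^{D_jt\psi}=e^{D_{j-1}t\psi}+O(\kappa_j)\quad\text{on }S_j.\tag{5.6}$$

Finally, $\mu_j^{[u_j]}\le C\mu_{j-1}^{[u_j]}$ by (5.3). So Lemma 4.3 and (4.2) at scale $j-1$ prove (I3) at scale $j$, with $K=O(1)$.

### 5.2 Approximation by simple random walk

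**Lemma 5.2.** *If $L$ is large enough, (I2) holds up to scale $n$ with $K=O(1)$.*

*Proof.* Let $\epsilon_j=\sup_{S_j}|\hat\pi_j-G_j|$. By symmetry and the definition of $D_{j-1}$, the function $\hat\pi_{j-1}-G_{j-1}$ vanishes to fourth order at $0$. For $k=y+\mathrm i\xi\in S_j$, (2.3) and (2.1) give
$$L|\hat\pi_{j-1}-G_{j-1}|\,|G_{j-1}|^{L-1}\le L\epsilon_{j-1}L^{-2}(1+\ell_j|\xi|)^4\,C_0e^{-c_0\ell_j^2|\xi|^2}\le C_1L^{-1}\epsilon_{j-1}.$$
The constants $c_0,C_0,C_1$ are absolute, because $(L-1)D_{j-1}u_{j-1}\in[\frac18\ell_j^2,2\ell_j^2]$.

The other terms in the binomial expansion of $\hat\pi_{j-1}^L-G_{j-1}^L$ are $O(\epsilon_{j-1}^2)$. This is $O(\kappa_j)$ by the induction hypothesis. With (5.3) and (5.6), we obtain
$$\epsilon_j\le C_1L^{-1}\epsilon_{j-1}+C\kappa_j.$$
We now fix $L\ge4C_1$. Since $\kappa_{j-1}\le2\kappa_j$, it follows that $\epsilon_j/\kappa_j\le\frac12\epsilon_{j-1}/\kappa_{j-1}+C$. Iterate from scale $2$. ∎

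**Lemma 5.3.** *(I4) holds up to scale $n$ with $K=O(1)$.*

*Proof.* Let $N_j=N$. For $i=j,\dots,3$, let $N_{i-1}$ be the reduction of $N_i$ at scale $i-1$. Each $N_i$ is short and admissible at scale $i$, with radius $\min\{r,\tau_i\}$.

*The mass.* By (5.4), (4.3) and (5.5), the ratio $M_i(N_i)/w_i(N)$ changes by a factor $1+O(\kappa_i)$ between scales $i-1$ and $i$. Let $l$ be the largest index $l\ge2$ with $u_l\le r$, or let $l=2$ if there is none. Then $1\le j-l\le C\log(u_j/r)$. At scale $l$ the ratio is $1+O(\kappa_l)$, by Lemma 4.4 or by Section 3.1.

Since $r\ge\kappa_j^2\tau_j$,
$$h_j^4-h_l^4\le Cg\log\kappa_j^{-1}=Cg(\log g^{-1}+2\log h_j)\le\tfrac12h_j^4.$$
Hence $\kappa_i\le2\kappa_j$ for $l\le i\le j$. Multiplying the factors proves the first bound.

*The transform.* Let $f_i=\phi_i^{N_i}-G_i^{N_i}$ and $q_i=G_{i-1}^{N_i}/G_{i-1}^{N_{i-1}}$. By (5.4), (4.3), Lemma 5.2 and (5.6),
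$$f_i-q_if_{i-1}=O(\kappa_i)\quad\text{on }S_i.$$
This entire function vanishes at $0$, so it is $O(\kappa_i\ell_i|k|)$ by (2.3). Likewise $f_2=O(\kappa_2\ell_2|k|)$.

On $S_j$ we have $|q_i|\le\exp(C\ell_i^2/\ell_j^2)$ by (2.1). Products of the $q_i$ are therefore bounded there, and
$$|f_j(k)|\le C|k|\sum_{i\le j}\kappa_i\ell_i\le C\kappa_j\ell_j|k|.\qquad∎$$

We record the combination of these two lemmas with (4.3). Let $i<n$, and let $N$ be admissible at scale $i$, with radius $r$ and with edges of length at most $2L^3u_i$. Then, for $k\in S_i$,
$$\Big|\frac{\hat\mu_i^N(k)}{w_i(N)}-G_i^N(k)\Big|\le C\min\Big\{1,\ \kappa_i\Big(\log\frac{u_i}r+\ell_i|k|\Big)\Big\}.\tag{5.7}$$

## 6 Weight of a loop

We now improve (5.1) to an asymptotic formula. In this section, $N$ is one of $[3\tau_j]$, $[u_j]$, $[2u_j]$ and $\times_{u_j}$. For the lines we take $k\in\mathbb C^4$ with $|k|\le1/\ell_j$, and for the cross we take $k=0$. Here and in Section 7, we abbreviate
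$$D=D_{j-1},\quad U=U_{j-1},\quad\kappa=\kappa_j,\quad\ell=\ell_j,\quad v=v_j,\quad J=J_j.$$

Let $\gamma$ be an active link of length $\tau\in[\tau_{j-1},\tau_j]$. Let $r(\gamma)$ be the least of the following numbers:

- $\tau_{j-2}$;
- the distances from the endpoints of $\gamma$ to the vertices of $N$;
- the difference $\alpha-\beta$, if $\gamma$ joins points $\alpha,\beta$ on different strands of the cross.

**Lemma 6.1.** *If $r=r(\gamma)\ge\kappa^2\tau_j$, then*
$$2g\,\frac{Z_\tau(N;k;X(\gamma)=0)}{Z_\tau(N;k)}=v(\tau)\Big[e^{-D\tau\psi(k)}+O\Big(\kappa\log\frac{u_j}r\Big)\Big].$$

*Proof.* Write $\Lambda=\log(u_j/r)$, $\sigma=\tau_{j-2}$ and $\mathcal Z=e^{\nu_{j-1}|N|}w_{j-1}(N)$. By (5.2) and (5.7),
$$Z_\tau(N;k)=\mathcal Z\,[e^{D|N|\psi(k)}+O(\kappa)].\tag{6.1}$$
The modulus of the exponential is bounded above and below. We evaluate the numerator in three steps.

*Step 1: gluing.* Identify the endpoints of $\gamma$. This gives a graph $N^*$ with at most six edges, whose only cycle is $\gamma$. Declare a link of $N^*$ of length at most $\sigma$ to be active when its endpoints are joined in $N$ by an active link of length at most $\tau$.

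Move the first endpoint of $\gamma$ by $s$ and the second by $t$, both in the direction of $\gamma$, where $|s|+|t|\le r$. By the definition of $r$, the resulting link of $N$ is still active. Its length is $\tau+t-s$, which is at most $\tau$ exactly when $t\le s$. Thus the new vertex has the type of the centre of a cross. Hence $N^*$ is $r$-regular, and
$$w_i(N^*)=U_iw_i(N).$$
Assign the parameter $0$ to the edges of the cycle, and $k$ to the other edges. On the event $X(\gamma)=0$, this reproduces the exponential factor for $N$.

*Step 2: lowering the memory.* On the event $X(\gamma)=0$, the increment between two points of $N^*$ does not depend on the path between them. Therefore
$$0\le H_\tau^N-H_\sigma^{N^*}\le2g\int\mathbf 1_{X(\gamma')=0}\,d\gamma',$$
where the integral is over shortest paths $\gamma'$ in $N^*$ of length greater than $\sigma$.

Fix such a path and subdivide at its endpoints. Then $\gamma'$ contains an edge $e_1$ of length at least $\sigma/8$. A shortest path covers at most half of the cycle. So the cycle contains an edge $e_2$, not in $\gamma'$, of length at least $\tau/16$. Both lengths are at least $5u_{j-3}$.

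Given the displacements of the other edges, $X(\gamma')=0$ determines $X_{e_1}$, and then $X(\gamma)=0$ determines $X_{e_2}$. Lower the memory to $\tau_{j-3}$, and apply Lemma 4.3 with $F=\{e_1,e_2\}$. With (4.2) and (I1), this gives
$$Z_\sigma(N^*;\mathrm{Re}\,k;X(\gamma)=X(\gamma')=0)\le C\ell^{-8}U\mathcal Z.$$
Integration over $\gamma'$ yields
$$Z_\tau(N;k;X(\gamma)=0)=Z_\sigma(N^*;k;X(\gamma)=0)+O(\kappa\ell^{-4}U\mathcal Z).\tag{6.2}$$

*Step 3: Fourier inversion.* In this step $\mu,\pi,G,w$ refer to scale $j-2$. Orient the edges of the cycle consistently. There are at most two, so one has length at least $\tau/2\ge6u_{j-2}$. Shorten it four times to obtain $N'$. Lemma 4.2, with $F$ consisting of this edge, gives
$$e^{-\nu_{j-2}|N|}Z_\sigma(N^*;k;X(\gamma)=0)=\int\hat\mu^{N'}(k,\mathrm i\xi)\,\hat\pi(\mathrm i\xi)^4\,d\xi+O(\kappa^{10}\ell^{-4}),\tag{6.3}$$
where the edges of the cycle now carry the parameter $\mathrm i\xi$.

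By (5.7), $\hat\mu^{N'}/w(N^*)$ differs from the bounded function $G^{N'}$ by at most $C\min\{1,\kappa(\Lambda+\ell|\xi|)\}$. By Lemma 5.2, at the point $\mathrm i\xi$,
$$|\hat\pi|^4\le|G|+C\kappa|\hat\pi|^3,\qquad|\hat\pi^4-G^4|\le C\kappa(|\hat\pi|^3+|G|^3).$$
We replace $\hat\mu^{N'}$ by $w(N^*)G^{N'}$, and then $\hat\pi^4$ by $G^4$. By (2.1) and Lemma 4.3, the total error in the integral is $O(\kappa\Lambda\ell^{-4})w(N^*)$. Since $w(N^*)\ge c\kappa^3$, the right side of (6.3) equals
$$w(N^*)\Big[e^{D_{j-2}(|N|-\tau)\psi(k)}\,p_{D_{j-2}\tau}(0)+O(\kappa\Lambda\ell^{-4})\Big].$$

By (5.3), (5.5) and (2.2), changing the index $j-2$ to $j-1$ costs a factor $1+O(\kappa)$. Also $p_{D\tau}(0)\asymp\ell^{-4}$. Thus (6.2) equals
$$\mathcal Z\,U\,p_{D\tau}(0)\big[e^{D(|N|-\tau)\psi(k)}+O(\kappa\Lambda)\big].$$
Multiply by $2g$ and divide by (6.1). ∎

Let $m_N(\tau)\,d\tau$ be the measure of the active links with length in $d\tau$. For $\tau\le\tau_j$,
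$$m_{[T]}(\tau)=T-\tau,\qquad m_{\times_{u_j}}(\tau)=2(2u_j-\tau)+2\tau=4u_j.\tag{6.4}$$
The term $2\tau$ arises because the region $\{|\alpha|+|\beta|\le\tau,\ \beta\le\alpha\}$ has area $\tau^2$.

**Corollary 6.2.** *For $N$ and $k$ as above,*
$$\frac{Z_{\tau_j}(N;k)}{Z_{\tau_{j-1}}(N;k)}=\exp\Big(-\int_{\tau_{j-1}}^{\tau_j}m_N(\tau)v(\tau)e^{-D\tau\psi(k)}d\tau+O(\kappa J)\Big).$$
*In particular, the ratio is $1+O(J)$.*

*Proof.* The function $\tau\mapsto Z_\tau(N;k)$ is Lipschitz, and it does not vanish by (6.1). For almost every $\tau$, $-\partial_\tau\log Z_\tau(N;k)$ is the integral, over active links of length $\tau$, of the left side in Lemma 6.1.

Among these links, those with $r(\gamma)\le s$ have measure $O(s)$, for every $s>0$. Hence $\log(u_j/r(\gamma))$ has integral $O(\tau)$. The error terms in Lemma 6.1 therefore contribute $O(\kappa\tau v(\tau))$.

For the links with $r(\gamma)<\kappa^2\tau_j$, we use (5.1). They contribute $O(g\ell^{-4}\kappa^2\tau)$, both to the derivative and to the claimed main term. This too is $O(\kappa\tau v(\tau))$, because $v(\tau)\asymp\kappa\ell^{-4}$. Now integrate over $\tau$. ∎

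## 7 Proof of main result

*Proof of Theorem 3.1.* Section 5 established (I2), (I3), (I4) and the last bound of (I1), with constants depending only on $L$. It remains to prove (I5), the recursions (3.1)–(3.2), and the rest of (I1).

*The bound (I5).* Let $k\in S_j$ be real. On the line $[3\tau_j]$, consider the path measures
$$\rho=e^{-3\nu_j\tau_j-H_{\tau_j}}\mathbb P,\qquad\tilde\rho=e^{-3\nu_j\tau_j-H_{\tau_{j-1}}}\mathbb P.$$
Then $\rho\le\tilde\rho$. With the weight $e^{k\cdot X(3\tau_j)}$, the mass of $\tilde\rho$ is $O(h_j)$ by Lemma 4.1 and (5.3). The mass of $\tilde\rho-\rho$ is $O(Jh_j)$ by Corollary 6.2.

Let $\tilde\Delta$ be defined like $\Delta_{j,3\tau_j}$, with the same heads and tails, but with $\tilde\rho$ in place of $\rho$. By (3.4),
$$\|\Delta_{j,3\tau_j}-\tilde\Delta\|_k\le CJh_j^2\le C\kappa.$$

To bound $\tilde\Delta$, choose a segment of length $u_{j-1}$ in the middle third of the line, at the same position in both copies. An exchange at these segments interchanges the final thirds. It preserves the initial thirds and the sum of the displacements. As in Lemma 2.1, $\tilde\Delta$ is therefore an integral of a bounded weight against $\Delta_{j-1,u_{j-1}}$ and the scale $j-1$ measures of the four remaining intervals. By (4.1) and Lemma 4.1,
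$$\|\tilde\Delta\|_k\le C\kappa^{35}h_j^4\le C\kappa.$$
This proves (I5). In particular, (4.1) now holds at scale $j$ as well.

*The recursions for $\nu$ and $D$.* Let $|k|\le1/\ell$. We shorten $[2u_j]$ to $[u_j]$ in two ways: once at scale $j$, using Lemma 2.1(ii) and (4.1), and $L$ times at scale $j-1$, using Lemma 4.2. The transforms involved are bounded away from zero, by (I2), (I4) and (5.7). We obtain
$$\frac{Z_{\tau_j}([2u_j];k)}{Z_{\tau_j}([u_j];k)}=e^{\nu_ju_j}\hat\pi_j(k)(1+O(\kappa^{10})),$$
$$\frac{Z_{\tau_{j-1}}([2u_j];k)}{Z_{\tau_{j-1}}([u_j];k)}=e^{\nu_{j-1}u_j}\hat\pi_{j-1}(k)^L(1+O(\kappa^{10})).$$
Divide the first identity by the second. Apply Corollary 6.2, with $m_{[2u_j]}-m_{[u_j]}=u_j$ and $\kappa^2=O(J)$. This gives
$$(\nu_j-\nu_{j-1})u_j+\log\frac{\hat\pi_j(k)}{\hat\pi_{j-1}(k)^L}=-u_j\int_{\tau_{j-1}}^{\tau_j}v(\tau)e^{-D\tau\psi(k)}d\tau+O(\kappa J).\tag{7.1}$$
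The logarithm is the principal one, and it is analytic because its argument is near $1$ by (5.3).

At $k=0$, (7.1) is (3.2). Next, differentiate (7.1) twice at $0$ in one coordinate of $k$, using Cauchy's estimate for the error. The result is
$$2(D_j-D_{j-1})u_j=2u_jDJ+O(\kappa J\ell^2).$$
Since $\ell^2\asymp Du_j$ and $J=O(\kappa)$, this is the recursion for $D_j$ in (3.1).

*The recursions for $a$ and $U$.* By Corollary 6.2 and (3.2),
$$\log\frac{M_j(N)}{M_{j-1}(N)}=\int_{\tau_{j-1}}^{\tau_j}\big(|N|-m_N(\tau)\big)v(\tau)\,d\tau+O(\kappa J).$$
By (6.4), the integral equals $J$ for $N=[u_j]$, and equals $0$ for $N=\times_{u_j}$. By Lemma 4.2, the corresponding values of $M_{j-1}(N)$ are $a_{j-1}$ and $U_{j-1}a_{j-1}^2$, up to factors $1+O(\kappa^7)$. Hence
$$\log\frac{a_j}{a_{j-1}}=J+O(\kappa J),\qquad\log\frac{U_ja_j^2}{U_{j-1}a_{j-1}^2}=O(\kappa J).$$
This proves (3.1) for $3\le j\le n$.

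Lemma 3.2 now gives the remaining bounds in (I1), with $K=O(1)$. All constants obtained are independent of $n$ and $g$, so the induction of Section 3.4 closes. This proves Theorem 3.1, and with it Theorems 1.1–1.3. ∎
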